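\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Sc}{\mathbb S^1}
\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathcal C}
\newcommand{\bi}{\mathbf i}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Leb}{\operatorname{Leb}}

\begin{document}

\title{Accessible partially hyperbolic diffeomorphisms\\ that are not Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}
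\maketitle

\begin{abstract}
Dolgopyat, Kanigowski and Rodriguez Hertz asked in \cite{DKRH} whether every volume preserving partially hyperbolic system with the accessibility property is Bernoulli. We give a negative answer in the class $\C^{1+\alpha}$, for every $\alpha<1$. The examples are center bunched diffeomorphisms of closed five dimensional manifolds. They have the Kolmogorov property, and they are not even loosely Bernoulli.

The construction uses a geodesic current carried by a horseshoe. It produces holonomies that fill a torus, although almost all of them have finite order. The Bernoulli property is then excluded by an abstract result on affine extensions (Theorem \ref{thm.abstract}). Our method does not reach the class $\C^2$.
\end{abstract}

\section{Introduction}

A basic aim of smooth ergodic theory is to read the statistical behavior of a diffeomorphism from the geometry of its invariant foliations. Throughout, $M$ is a closed connected manifold and $f:M\to M$ is a diffeomorphism preserving a smooth volume. We say that $f$ is \emph{Bernoulli} if it is measurably isomorphic to the shift of an independent identically distributed process. It is \emph{Kolmogorov} if all its nontrivial factors have positive entropy. The first property implies the second. The converse holds for $\C^{1+\alpha}$ maps without zero Lyapunov exponents \cite{Pesin}. When zero exponents are allowed, the best understood setting is the following.

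\begin{definition}
The map $f$ is partially hyperbolic if there are a continuous Riemannian metric and a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s,E^u\neq0$, such that unit vectors $v^*\in E^*_x$ satisfy
\[
\|Df v^s\|<\min\{1,\|Dfv^c\|\},\qquad \|Dfv^u\|>\max\{1,\|Dfv^c\|\}.
\]
It is center bunched if moreover $\|Dfv^s\|<\|Dfv^c\|/\|Df\bar v^c\|<\|Dfv^u\|$ for all unit $v^c,\bar v^c\in E^c_x$. It is accessible if any two points are joined by finitely many arcs, each lying in a leaf of one of the foliations $W^s,W^u$ tangent to $E^s,E^u$.
\end{definition}

Burns and Wilkinson \cite{BW} proved that a $\C^2$ center bunched accessible map is Kolmogorov. With stronger bunching the same is true in the class $\C^{1+\alpha}$ (see also \cite{Brown}). It is even enough that $f$ be \emph{essentially} accessible, that is, that measurable unions of accessibility classes have zero or full volume. One would like to know whether accessibility gives more.

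\smallskip
\noindent\textbf{Question} (Question 1.8 in the arXiv version of \cite{DKRH})\textbf{:} \emph{Is every volume preserving partially hyperbolic system with the accessibility property Bernoulli?}
\smallskip

Several results point to a positive answer. Weakly mixing isometric extensions of Bernoulli shifts are Bernoulli \cite{Rud78}. Bernoulli maps contain a $\C^1$ open and dense subset of the conservative partially hyperbolic $\C^r$ diffeomorphisms, $r>1$ \cite{ACW}. The main theorem of \cite{DKRH} says that exponentially mixing $\C^{1+\alpha}$ diffeomorphisms are Bernoulli. Further classes are treated in \cite{PTV,Kan} and, recently, in \cite{Dou,DQ}.

\paragraph{Smooth Kolmogorov systems that are not Bernoulli}
The first example is due to Katok \cite{Katok}. Rudolph \cite{Rud88} obtained smooth versions of Kalikow's $T,T^{-1}$ transformation \cite{Kal}. Later came four dimensional examples \cite{KRHV}, and examples with fast polynomial mixing \cite{DDKN}. All are skew products in which a hyperbolic base drives a flow, or an $\R^d$ action, on the fiber. Paths along $W^s$ and $W^u$ cannot leave an orbit of this action, so these systems are at best essentially accessible.

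This feature is used in the proofs. The fiber point plays the role of a frozen scenery, and two different sceneries cannot be matched. In an accessible system the base modifies the scenery all the time, and in every direction. We show that such modifications can be transitive on the fiber and still be too poor to match two sceneries.

\subsection{A negative answer in the class $\C^{1+\alpha}$}

\begin{theoremA}
Let $0<\alpha<1$ and $0<\varepsilon<\frac12$. There exist a closed five dimensional manifold $M$ and a volume preserving partially hyperbolic diffeomorphism $f:M\to M$ of class $\C^{1+\alpha}$ such that:
\begin{enumerate}
\item $f$ multiplies lengths by $e^{-1}$ on $E^s$ and by $e$ on $E^u$, and $\|Df^{\pm1}|E^c\|\le e^{\varepsilon}$; in particular $f$ is center bunched;
\item $f$ is accessible;
\item $f$ is Kolmogorov;
\item $f$ is not Bernoulli.
\end{enumerate}
\end{theoremA}

\begin{remark}
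The map $f$ is the time-one map of a flow on a torus bundle over the unit tangent bundle of a hyperbolic surface. Its center foliation is smooth, and $f$ is $\C^\infty$ outside a closed invariant set of zero volume.
\end{remark}

The class $\C^{1+\alpha}$ is the one in which \cite{DKRH} works. We do not answer the Question for $\C^2$ maps. In our construction $1+\alpha$ is at most the dimension of a Cantor set in a surface, and it is essential that this Cantor set have zero area.

The failure of the Bernoulli property survives inducing. Recall that an ergodic system of finite positive entropy is \emph{loosely Bernoulli} precisely when its first return map to some set of positive measure is Bernoulli \cite{ORW}.

\begin{theoremB}
The map $f$ of Theorem A can be chosen so that it is not loosely Bernoulli. Moreover, there is a real analytic diffeomorphism of $M$ which is a $\C^{1+\alpha}$ limit of such maps.
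\end{theoremB}

\subsection{Ideas of the proofs}

We begin with a flat $\T^2$ bundle over a geodesic flow, whose monodromy consists of powers of a hyperbolic matrix $A$. Along a typical geodesic the exponent of $A$ behaves like a centered random walk, so the horizontal flow is of $T,T^{-1}$ type. Then we add a vertical drift. It is the rate at which the geodesic crosses the leaves of a vector valued geodesic current $\nu$. As in the classical correspondence between currents, cocycles and cross ratios \cite{Bon,Otal,Led}, the holonomy around a quadrilateral is given by the $\nu$-mass of a rectangle of geodesics. These masses vary continuously, and this yields accessibility.

We take for $\nu$ a Bernoulli measure with rational weights on a horseshoe of large dimension. The large dimension makes the drift $\C^{1+\alpha}$. On the other hand, the mass of a rectangle is a devil's staircase as a function of its corners. Consequently, in suitable coordinates, a typical orbit of length $N$ sees only translations by torsion points whose order is polynomial in $N$. The matrix $A$ preserves these finite groups, so the scenery can be modified in only polynomially many ways.

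A polynomial loss can be absorbed by an induction on scales. The scheme of this induction is Kalikow's \cite{Kal}, and the use of mixing in the fiber follows \cite{DDKN}. We implement it with trigonometric majorants and Katznelson's independence argument \cite{Ktz}.

\subsection*{Organization of the article}
Section \ref{sec.prelim} fixes notation and recalls the results that we quote. Section \ref{sec.abstract} contains the abstract theorem. In Section \ref{sec.prep} we construct the current and the flow. Theorems A and B are proved in Sections \ref{sec.A} and \ref{sec.B}. The Appendix proves a standard estimate on the winding of geodesics.

\section{Preliminaries}\label{sec.prelim}

The letter $C$ denotes positive constants that may change from line to line.

\subsection{Kolmogorov and Bernoulli systems}

We use two facts from \cite{Rok}. A system is Kolmogorov if and only if its Pinsker $\sigma$-algebra is trivial. If $\mathcal P_1\le\mathcal P_2\le\cdots$ are finite partitions which together generate the $\sigma$-algebra, then the Pinsker $\sigma$-algebra is generated, modulo null sets, by the tails $\bigcap_n\bigvee_{i\ge n}f^{-i}\mathcal P_k$. The same holds with $f^{-1}$ in place of $f$.

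About Bernoulli systems we only need the following form of the blowing-up property of \cite{MS}.

\begin{lemma}\label{lem.blow}
Let $(Y,\zeta,R)$ be Bernoulli and let $\mathcal Q$ be a finite partition. There are $\delta>0$ and sets $Y_n$ with $\zeta(Y_n)\to1$ such that, for large $n$, the following holds. If $U,U'\subset Y_n$ have measure at least $e^{-\delta n}$, then there are $z\in U$, $z'\in U'$ with $\mathcal Q(R^tz)=\mathcal Q(R^tz')$ for at least $0.9n$ times $t\in[0,n)$.
\end{lemma}

\begin{proof}
Identify $R$ with a shift with a product measure, over a countable alphabet. Choose a labeling $\mathcal Q'$ that depends only on the coordinates in some interval $[-l,l]$ and differs from $\mathcal Q$ on a set of measure less than $1/100$. Let $Y_n$ consist of the points that visit this set at most $n/50$ times in $[0,n)$. Then $\zeta(Y_n)\to1$ by the ergodic theorem.

Project $U,U'$ to the coordinates in $[-l,n+l)$. By the concentration inequality for product measures \cite{Marton}, two sets of words of length $n'$ and of measure at least $e^{-\delta n'}$ are at Hamming distance at most $\sqrt{2\delta}\,n'$. Changing one symbol changes at most $2l+1$ of the $\mathcal Q'$-labels. So it suffices to take $(2l+1)\sqrt{2\delta}<1/50$.
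\end{proof}

\subsection{The toral automorphism}

We fix $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, acting on $\T^2=\R^2/\Z^2$. It is symmetric, with eigenvalues $\lambda^{\pm1}$, where $2<\lambda<e$. Write $k^+,k^-$ for the coordinates of $k\in\R^2$ in an orthonormal eigenbasis. For $k\in\Z^2\setminus\{0\}$ we have $|k^+k^-|\ge1/\sqrt5$.

\begin{lemma}\label{lem.indep}
Let $k_1,\dots,k_b\in\Z^2$ have norm at most $D$. Let $a_1,\dots,a_b$ be integers with $\lambda^{|a_i-a_l|}>\sqrt5\,bD^2$ for $i\ne l$. If $\sum A^{a_i}k_i=0$, then all $k_i$ vanish.
\end{lemma}

\begin{proof}
Otherwise take the largest $a_i$ with $k_i\neq0$. The $+$ coordinate of its term has modulus at least $\lambda^{a_i}/(\sqrt5D)$. That of any other term is less than $1/b$ times this number.
\end{proof}

\subsection{Geodesics of the hyperbolic plane}

Let $\Hy$ be the hyperbolic plane. In the disc model we denote its center by $o$ and its boundary by $\Sc$. The geodesic flow on $T^1\Hy$ is $\varphi_t$. A vector $w$ has a base point $p(w)$, and backward and forward endpoints $\xi^-(w),\xi^+(w)$. The space of oriented geodesics is
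\[
\G=\{(\xi,\eta)\in\Sc\times\Sc:\xi\neq\eta\}.
\]
A \emph{rectangle} is a product $I\times I'\subset\G$ of two disjoint closed arcs.

In the hyperboloid model, $\G$ is diffeomorphic to the set of unit spacelike vectors: a geodesic is identified with its normal. We put $\sd(g,p)=\operatorname{sign}\langle g,p\rangle$. This records the side of $g$ on which $p$ lies, and it makes sense for $p\in\Hy\cup\Sc$. If $w=(p,v)$, then
\begin{equation}\label{eq.side}
\sd(g,p(\varphi_tw))=\operatorname{sign}\big(\langle g,p\rangle\cosh t+\langle g,v\rangle\sinh t\big).
\end{equation}

\subsection{The surface}\label{subsec.surface}

Take a closed oriented hyperbolic surface and a harmonic $1$-form whose group of periods is $\Z$. On the associated cyclic cover of degree $d$, this form divided by $d$ again has group of periods $\Z$. Taking $d$ large, we get a closed surface $\Sigma=\Gamma\backslash\Hy$ and a harmonic form $\omega$, with group of periods $\Z$, such that
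\begin{equation}\label{eq.small}
\|\omega\|_\infty\log\lambda\le\varepsilon .
\end{equation}
Let $\Theta:\Hy\to\R$ be a primitive of $\omega$. Then $\Theta(\gamma p)=\Theta(p)+h(\gamma)$ for a surjective homomorphism $h:\Gamma\to\Z$. Put $\Gamma_0=\ker h$. By a theorem of Rees \cite{Rees}, a $\Z$-cover of a closed hyperbolic surface is of divergence type:
\begin{equation}\label{eq.rees}
\sum_{\gamma\in\Gamma_0}e^{-d(o,\gamma o)}=\infty .
\end{equation}

Let $\mu$ be the Liouville probability on $T^1\Sigma$, and let $S_n(w)=\Theta(p(\varphi_nw))-\Theta(p(w))$. Since $\varphi_1$ is ergodic and $\omega$ is an odd function on $T^1\Sigma$, we have $S_n/n\to0$ almost everywhere. The next estimate is proved in the Appendix.

\begin{lemma}\label{lem.winding}
For every $R>0$ there is $C$ such that $\mu(|S_n|\le R)\le Cn^{-1/2}$ for all $n\geq1$.
\end{lemma}

\section{Ruling out the Bernoulli property}\label{sec.abstract}

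In this section we are given:
\begin{itemize}
\item an invertible probability preserving system $(X,\mu,T)$;
\item a bounded measurable function $j:X\to\Z$, with Birkhoff sums $j_n$;
\item a measurable function $v:X\to\T^2$.
\end{itemize}
The skew product
\[
F(x,y)=(Tx,\,A^{j(x)}y+v(x))
\]
preserves $\zeta=\mu\times\Leb$. We write $F^n(x,y)=(T^nx,F^n_xy)$, and we assume the following.
\begin{enumerate}
\item[H1] $j_n/n\to0$ almost everywhere.
\item[H2] $\mu(j_n=0)\le Cn^{-1/2}$ for all $n\ge1$.
\item[H3] There is an integer $q\ge2$ such that $\mu(q^kv\ne0)\le C2^{-k}$ for all $k\ge1$.
\end{enumerate}

\begin{theorem}\label{thm.abstract}
Assume H1--H3. Then for every set $E$ with $\zeta(E)>0$, the first return map $F_E$ is not Bernoulli.
\end{theorem}

The main step is Proposition \ref{prop.match}, which involves only sequences of affine maps.

Put $q(N)=q^{\lceil2\log_2N\rceil}$. Let $\mathcal A(N)$ be the set of maps $y\mapsto A^ay+c$ of $\T^2$ with $a\in\Z$, $|a|\le N^2$ and $q(N)c=0$. We call $a$ the \emph{height} of the map. There is $B$, depending only on $q$, such that $\#\mathcal A(N)\le N^B$ for $N\ge2$.

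\begin{definition}
A path of length $N$ is a sequence $(L_t)_{0\le t<N}$ of maps $L_ty=A^{a_t}y+c_t$ with $L_0=\mathrm{id}$. Its block of length $n$ at $s$ is the path $(L_{s+t}L_s^{-1})_{0\le t<n}$. The path is regular if every $L_t$ belongs to $\mathcal A(N)$ and no height occurs more than $N^{9/10}$ times.
\end{definition}

Given a large integer $n_0$, define
\[
n_{k+1}=n_k^{50},\qquad \beta_0=\tfrac14,\qquad\beta_{k+1}=\beta_k+n_k^{-1/2}.
\]
For $n_0$ large all $\beta_k$ are less than $\frac12$. In a path of length $n_k$, we call a time $t$ \emph{sound} if for every $i\le k$ the block of length $n_i$ at $n_i\lfloor t/n_i\rfloor$ is regular.

\begin{definition}
For $r_0>0$, let $\mathcal M_k$ be the set of $(y,y')\in\T^2\times\T^2$ with the following property. There are paths $(L_t),(L'_t)$ of length $n_k$, and at least $\beta_kn_k$ times $t$ which are sound for both and satisfy $d(L_ty,L'_ty')\le r_0$.
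\end{definition}

\begin{proposition}\label{prop.match}
For every sufficiently large $n_0$ there is $r_0>0$ such that the outer Lebesgue measure of $\mathcal M_k$ tends to zero as $k\to\infty$.
\end{proposition}

\begin{proof}
We say that a trigonometric polynomial on $\T^2\times\T^2$ has degree at most $D$ if both components of each of its frequencies have norm at most $D$. We construct trigonometric polynomials $P_k\ge0$ such that
\begin{equation}\label{eq.ind}
P_k\ge1\ \text{ on }\mathcal M_k,\qquad\deg P_k\le e^{2n_k^2},\qquad\int P_k\le n_k^{-200B}.
\end{equation}

Let $D=\lfloor e^{n_0}\rfloor$ and
\[
P(y)=2\prod_{i=1}^2\Big|\frac1D\sum_{l=0}^{D-1}e^{2\pi\sqrt{-1}\,ly_i}\Big|^2 .
\]
Then $P(0)=2$ and $\int P=2D^{-2}$. Choose $r_0$ so that $P\ge1$ on the closed $r_0$-ball around $0$, and put
\[
P_0(y,y')=\sum_{L,L'\in\mathcal A(n_0)}P(Ly-L'y').
\]
A path with a sound time is regular, so $P_0\ge1$ on $\mathcal M_0$. The degree of $P_0$ is at most $\sqrt2D\lambda^{n_0^2}$, and its integral is at most $2n_0^{2B}D^{-2}$. This gives \eqref{eq.ind} for $k=0$ if $n_0$ is large.

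Suppose that $P_k$ has been constructed, and write $n=n_k$, $N=n_{k+1}$. Define
\[
P_{k+1}(y,y')=\sum\ \prod_{i=1}^{100}P_k(K_iy,K'_iy').
\]
The sum is over all $K_i,K_i'\in\mathcal A(N)$ such that the heights of $K_1,\dots,K_{100}$ differ pairwise by more than $n^3$, and likewise for $K'_1,\dots,K'_{100}$.

The degree of $P_{k+1}$ is at most $100\lambda^{N^2}e^{2n^2}\le e^{2N^2}$. Since $\lambda^{n^3}>100\sqrt5e^{4n^2}$, Lemma \ref{lem.indep} applies to the frequencies in $y$ and, separately, to those in $y'$. So only the constant terms contribute to the integral of each product. As $n^{-200B}=N^{-4B}$, we get
\[
\int P_{k+1}\le\Big(N^{2B}\int P_k\Big)^{100}\le N^{-200B}.
\]

Finally let $(y,y')\in\mathcal M_{k+1}$, with paths $(L_t),(L_t')$. Both paths are regular. Divide $[0,N)$ into intervals $[s,s+n)$ with $s\in n\Z$. Call $s$ \emph{rich} if its interval contains at least $\beta_kn$ of the times counted in the definition of $\mathcal M_{k+1}$. The number of rich $s$ is at least
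\[
(\beta_{k+1}-\beta_k)N/n=N^{0.97}.
\]
If $s$ is rich, the two blocks at $s$ show that $(L_sy,L'_sy')\in\mathcal M_k$.

We now select rich times one after another. After selecting $s$, we discard every time at which one of the paths has a height within $n^3$ of its height at $s$. By regularity this discards at most $2(2n^3+1)N^{0.9}\le6N^{0.96}$ times. So for $n_0$ large we can make $100$ selections. They give a term of $P_{k+1}(y,y')$ which is at least $1$.
\end{proof}

Now fix $E$, and let $\zeta_E$ be the normalized restriction of $\zeta$. For $z=(x,y)\in E$ let $R_t(z)$ be the $t$-th return time to $E$. The \emph{path of $z$} is $L_t=F_x^{R_t(z)}$. Its block at $s$ is the path of $F_E^sz$.

\begin{lemma}\label{lem.regular}
The set of $z\in E$ whose path of length $N$ is not regular has $\zeta_E$-measure at most $C_EN^{-1/10}$.
\end{lemma}

\begin{proof}
We may assume that $N$ is large. Let $\ell=\lceil N^{1.1}\rceil$. We remove three sets.

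By Kac's lemma $\int_ER_N\,d\zeta\le N$. So $R_N\le\ell$ outside a set of $\zeta$-measure at most $N^{-0.1}$.

By H3 we have $q(N)v(T^tx)=0$ for all $0\le t<\ell$, outside a set of measure at most $C\ell N^{-2}$.

By H2, the number of pairs $s,t\in[0,\ell]$ with $j_s=j_t$ has expectation at most $C\ell^{3/2}$. So this number is at most $N^{1.8}$ outside a set of measure at most $CN^{-0.15}$.

For the remaining points the heights are bounded by $\ell\|j\|_\infty\le N^2$, and none occurs more than $N^{0.9}$ times. The translation parts are sums of images of the $v(T^tx)$ under integer matrices, so they are annihilated by $q(N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.abstract}]
Suppose that $F_E$ is Bernoulli. Choose $n_0$ so large that Proposition \ref{prop.match} applies and $C_E\sum_in_i^{-1/10}\le1/100$. Take the corresponding $r_0$. Partition $\T^2$ into finitely many sets of diameter less than $r_0/3$, and let $\mathcal Q$ be the induced partition of $E$. Let $\delta$ and $Y_n$ be given by Lemma \ref{lem.blow}.

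Put $n=n_k$. Let $G\subset Y_n$ be the set of points whose path of length $n$ has at least $0.9n$ sound times and satisfies $\lambda^{|a_t|}\le e^{\delta n/8}$ for all $t<n$. By Lemma \ref{lem.regular}, the expected proportion of times that are not sound is at most $1/100$. So the first condition has probability at least $0.9$. The probability of the second tends to $1$, by H1 and because $R_t/t$ has a finite limit almost everywhere. Hence $\zeta_E(G)\ge\frac12$ for large $k$.

Divide $\T^2$ into squares of side $1/\lceil e^{\delta n/4}\rceil$. Call a square $Q$ \emph{heavy} if
\[
\zeta_E\big(G\cap(X\times Q)\big)\ge\tfrac14\Leb(Q).
\]
The part of $G$ over the heavy squares has $\zeta_E$-measure at least $\frac14$. So these squares have total area at least $\zeta(E)/4$.

Let $Q,Q'$ be heavy. For large $k$ we have $\frac14\Leb(Q)\ge e^{-\delta n}$. Lemma \ref{lem.blow} gives points $(x,\bar y),(x',\bar y')\in G$, with $\bar y\in Q$ and $\bar y'\in Q'$, whose paths satisfy $d(L_t\bar y,L'_t\bar y')\le r_0/3$ for at least $0.9n$ times. At least $0.7n$ of these times are sound for both paths. The sets $L_tQ$ and $L'_tQ'$ have diameter at most $\sqrt2e^{-\delta n/8}$, which is less than $r_0/3$ for large $k$. Therefore $Q\times Q'\subset\mathcal M_k$.

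So $\mathcal M_k$ contains a set of measure $\zeta(E)^2/16$ for all large $k$. This contradicts Proposition \ref{prop.match}.
\end{proof}

\section{Extending the geodesic flow: preparations for Theorems A and B}\label{sec.prep}

We fix $\alpha$, $\varepsilon$ and the surface of Section \ref{subsec.surface}. Put $\theta=(1+\alpha)/2<1$.

\subsection{A horseshoe without monodromy}

The following is the usual extraction of a Schottky semigroup from a group of large growth. Derivatives are taken on $\Sc$.

\begin{lemma}\label{lem.schottky}
There are disjoint closed arcs $J_-,J_+$, each shorter than a half circle, and elements $\gamma_1,\dots,\gamma_m\in\Gamma_0$, $m\geq2$, such that for both signs:
\begin{enumerate}
\item the arcs $\gamma_i^{\pm1}J_\pm$ are pairwise disjoint and contained in $J_\pm$;
\item $m^{-1/\theta}\le|(\gamma_i^{\pm1})'|\le1/(2m)$ on $J_\pm$.
\end{enumerate}
\end{lemma}

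\begin{proof}
Fix $\theta<\theta_1<\theta_2<1$. The constants below do not depend on $T$. By \eqref{eq.rees} there are arbitrarily large $T$ for which at least $e^{\theta_2T}$ elements of $\Gamma_0$ satisfy $|d(o,\gamma o)-T|\le1$. Let $x^\pm(\gamma)\in\Sc$ be the direction of $\gamma^{\pm1}o$ seen from $o$.

The group $\Gamma_0$ is a nontrivial normal subgroup of $\Gamma$, so it fixes no point of $\Sc$. By compactness there are $\kappa>0$ and a finite set $\Gamma_1\subset\Gamma_0$ such that, for all $x,x'\in\Sc$, some $\bar\gamma\in\Gamma_1$ has $d(\bar\gamma x,x')\ge10\kappa$. As $T\to\infty$, the points $x^+(\bar\gamma\gamma)$ and $x^-(\bar\gamma\gamma)$ are uniformly close to $\bar\gamma x^+(\gamma)$ and $x^-(\gamma)$.

Multiply each of our elements by a suitable $\bar\gamma$, and apply the pigeonhole principle. We get $C^{-1}e^{\theta_2T}$ elements with $|d(o,\gamma o)-T|\le C$ and $d(x^\pm(\gamma),x_0^\pm)\le\kappa$, where $d(x_0^+,x_0^-)\ge7\kappa$. Let $J_\pm$ be the arc of radius $2\kappa$ around $x_0^\pm$. Recall that
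\[
|\gamma'(x)|=\frac{1-|\gamma^{-1}o|^2}{|x-\gamma^{-1}o|^2},\qquad|\gamma x-\gamma o|^2=|\gamma'(x)|\,|\gamma'(o)|\qquad(x\in\Sc).
\]
Hence $|(\gamma^{\pm1})'|$ lies between $C^{-1}e^{-T}$ and $Ce^{-T}$ on $J_\pm$, and $\gamma^{\pm1}J_\pm$ lies within $Ce^{-T}$ of $x^\pm(\gamma)$. In particular $\gamma^{\pm1}J_\pm\subset J_\pm$.

If two of these arcs meet, the corresponding points $\gamma^{\pm1}o$ are at bounded hyperbolic distance. By discreteness each arc meets a bounded number of the others. So for large $T$ we can keep $m=\lceil e^{\theta_1T}\rceil$ elements satisfying (1). Then (2) follows from $\theta<\theta_1<1$.
\end{proof}

Let $\Omega=\{1,\dots,m\}^\Z$, with the uniform Bernoulli measure $\mathbb P$ and the shift $\mathsf S$. The arcs
\[
\gamma_{i_0}\cdots\gamma_{i_{k-1}}J_+\qquad\text{and}\qquad\gamma_{i_{-1}}^{-1}\cdots\gamma_{i_{-k}}^{-1}J_-
\]
are said to be of \emph{level} $k$. For $\bi\in\Omega$ they shrink to points $\eta(\bi)$ and $\xi(\bi)$. The map $\pi=(\xi,\eta):\Omega\to\G$ satisfies $\pi(\mathsf S\bi)=\gamma_{i_0}^{-1}\pi(\bi)$.

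The arcs of level $k$ have total length at most $C2^{-k}$, and any two of them are at distance at least $C^{-1}m^{-k/\theta}$. So $\pi_*\mathbb P$ is a product of two measures, each giving mass at most $Cr^\theta$ to arcs of length $r$.

\subsection{The current}

\begin{proposition}\label{prop.current}
There are an $\R^2$-valued Radon measure $\nu$ on $\G$ and an integer $q\geq2$ with the following properties.
\begin{enumerate}
\item[(a)] $\nu(\gamma U)=A^{h(\gamma)}\nu(U)$ for $\gamma\in\Gamma$ and relatively compact Borel sets $U$.
\item[(b)] Each eigencoordinate of $\nu$ is a measure of constant sign, and it does not vanish on $J_-\times J_+$.
\item[(c)] Locally uniformly, $|\nu|(B(g,r))\le Cr^{1+\alpha}$. The geodesics with a given endpoint form a $|\nu|$-null set.
\item[(d)] For each compact $K\subset\G$ there are closed sets $Z_1\supset Z_2\supset\cdots$ in $\Sc$, with $\Leb(Z_k)\le C2^{-k}$, such that $K\cap\supp\nu\subset Z\times Z$ for $Z=\bigcap Z_k$. For all large $k$, we have $q^k\nu(I\times I')\in\Z^2$ whenever $I\times I'\subset K$ is a rectangle and the endpoints of $I$ and $I'$ are outside $Z_k$.
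\end{enumerate}
\end{proposition}

\begin{proof}
Let $e_1=(1,0)$. On $\Gamma\times\Omega$ consider the vector measure $\hat\nu$ which equals $A^{h(\gamma)}e_1\cdot\mathbb P$ on $\{\gamma\}\times\Omega$. Its eigencoordinates have constant sign, since $A$ has positive eigenvalues. The bijection
\[
\hat{\mathsf S}(\gamma,\bi)=(\gamma\gamma_{i_0},\mathsf S\bi)
\]
preserves $\hat\nu$, because $h(\gamma_i)=0$. It also preserves the map $\hat\pi(\gamma,\bi)=\gamma\pi(\bi)$.

Follow an orbit of $\hat{\mathsf S}$. The points $\gamma o$ stay at bounded distance from the geodesic $\hat\pi(\gamma,\bi)$, and consecutive ones are at bounded distance from each other. They converge to the two endpoints of this geodesic. Also $d(o,\gamma_{i_0}\cdots\gamma_{i_n}o)\to\infty$ uniformly in $\bi$, by Lemma \ref{lem.schottky}(2).

So, given a compact $K$, there is $R$ such that every orbit in $\hat\pi^{-1}K$ has a last point with $d(o,\gamma o)\le R$. The set
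\[
D=\{(\gamma,\bi):\ d(o,\gamma o)\le R,\ \ d(o,\gamma\gamma_{i_0}\cdots\gamma_{i_n}o)>R\text{ for all }n\ge0\}
\]
meets each such orbit exactly once. By uniformity, it is a finite union of sets $\{\gamma\}\times(\text{cylinder})$. For Borel $U\subset K$ put
\[
\nu(U)=\hat\nu(D\cap\hat\pi^{-1}U).
\]
As $\hat\nu$ is invariant, any Borel set that meets each orbit in $\hat\pi^{-1}U$ exactly once gives the same value. So $\nu$ is well defined. Left multiplication by $\Gamma$ commutes with $\hat{\mathsf S}$, and this gives (a).

The set $\{\mathrm{id}\}\times\Omega$ is mapped into $J_-\times J_+$, and it is covered by countably many iterates of $D$ when $K\supset J_-\times J_+$. This gives (b).

On $K$, the measure $\nu$ is a finite sum of integer vectors times M\"obius images of restrictions of $\pi_*\mathbb P$. Since $2\theta=1+\alpha$, we get (c).

For (d), use the set $D$ of a compact neighborhood of $K$. Let $Z_k$ be the union of the images of the arcs of level $k$ under the finitely many $\gamma$ that occur in $D$. Suppose that the endpoints of $I,I'$ avoid $Z_k$. Then each of these images is contained in $I$ or disjoint from it, and likewise for $I'$. So for large $k$ the set $D\cap\hat\pi^{-1}(I\times I')$ depends only on $\gamma$ and $i_{-k},\dots,i_{k-1}$. Its measure is in $m^{-2k}\Z^2$, and we take $q=m^2$.
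\end{proof}

From now on we use only properties (a)--(d) of $\nu$.

\subsection{The flow and its regularity}

Fix a smooth function $\psi\ge0$ supported in $[-1,1]$, with $\int\psi=1$. If $g\in\G$ crosses the geodesic of $w$, let $t(w,g)$ be the crossing time. Define
\[
\tau(w)=\int\psi(t(w,g))\,d\nu(g)\in\R^2,\qquad\sigma(w,g)=\int\psi(t)\sd(g,p(\varphi_tw))\,dt .
\]
The first integrand is understood to be zero when there is no crossing.

By \eqref{eq.side}, both $\psi(t(w,g))$ and $\sigma(w,g)$ are functions of $(a,b)=(\langle g,p\rangle,\langle g,v\rangle)$, where $w=(p,v)$. They are homogeneous of degree zero. They are smooth away from the origin: they are locally constant where $|a|>|b|\tanh1$, and $t(w,g)=\operatorname{artanh}(-a/b)$ where $|a|<|b|$.

\begin{lemma}\label{lem.reg}
Let $\Psi$ be smooth and homogeneous of degree zero on $\R^2\setminus\{0\}$. Let $\nu'$ be a signed measure on a compact set $K\subset\G$, with $|\nu'|(B(g,r))\le C_0r^{1+\alpha}$. Then
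\[
w=(p,v)\mapsto\int\Psi(\langle g,p\rangle,\langle g,v\rangle)\,d\nu'(g)
\]
is $\C^{1+\alpha}$, with local bounds that depend only on $\Psi,K,C_0$.
\end{lemma}

\begin{proof}
Let $w$ range over a compact set. If $|(\langle g,p\rangle,\langle g,v\rangle)|\le r$, then $g$ is within $Cr$ of the geodesic of $w$, with one of its two orientations. These $g$ have mass at most $Cr^{1+\alpha}$.

Use a smooth dyadic partition of unity to write $\Psi=\sum\Psi_l$, with $\Psi_l$ supported where $|(a,b)|$ is comparable to $2^{-l}$. Only $l\ge-C$ matter. The integral $\tau_l$ associated to $\Psi_l$ is smooth, and $\|\tau_l\|_{\C^i}\le C2^{l(i-1-\alpha)}$ for $i=0,1,2$. So $\sum\tau_l$ converges in $\C^1$. At two points at distance $d$, its derivatives differ by at most
\[
C\sum_l\min\{2^{-l\alpha},\,d\,2^{l(1-\alpha)}\}\le Cd^\alpha.\qedhere
\]
\end{proof}

Locally in $w$, only a compact set of geodesics contributes to $\tau$. So $\tau$ is $\C^{1+\alpha}$. It is smooth near $w$ unless the geodesic of $w$, with some orientation, is in $\supp\nu$. By (a) we have $\tau(\gamma w)=A^{h(\gamma)}\tau(w)$.

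Let $\Gamma$ act on $T^1\Hy\times\T^2$ by $\gamma(w,y)=(\gamma w,A^{h(\gamma)}y)$. The quotient $M$ is a closed real analytic five dimensional manifold, and the Liouville and Haar measures define a volume on it. The formula
\begin{equation}\label{eq.flow}
f_t(w,y)=\Big(\varphi_tw,\ y+\int_0^t\tau(\varphi_sw)\,ds\Big)
\end{equation}
defines a volume preserving $\C^{1+\alpha}$ flow on $M$. Our example is $f=f_1$.

\subsection{Two primitives of the drift}

By (d), $\supp\nu$ is locally compact and totally disconnected. The geodesics of $\supp\nu$ that pass through $o$ form a compact set. So they are contained in a compact and relatively open set $W\subset\supp\nu$. Define $s:\supp\nu\to\{\pm1\}$ by $s=1$ on $W$ and $s(g)=\sd(g,o)$ elsewhere. This function is locally constant. Put
\[
u^\pm(w)=\pm\frac12\int\big(\sigma(w,g)-s(g)\big)\sd(g,\xi^\pm(w))\,d\nu(g).
\]
The integrand is bounded, and it has compact support locally uniformly in $w$. By (c) and dominated convergence, $u^\pm$ are continuous. For $\gamma\in\Gamma$ and $\eta\in\Sc$ we also put
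\[
c(\gamma,\eta)=\frac12\int\big(s(g)-s(\gamma g)\big)\sd(g,\eta)\,d\nu(g).
\]

\begin{lemma}\label{lem.u}
The functions $u^\pm$ have the following properties.
\begin{enumerate}
\item $u^\pm(\varphi_tw)-u^\pm(w)=\int_0^t\tau(\varphi_sw)\,ds$.
\item $u^\pm(\gamma w)=A^{h(\gamma)}\big(u^\pm(w)\pm c(\gamma,\xi^\pm(w))\big)$.
\item On compact sets, $|u^\pm(w)-u^\pm(w')|\le Cd(w,w')$ whenever $\xi^\pm(w)=\xi^\pm(w')$.
\item $u^+-u^-=b(\xi^-,\xi^+)$ for a continuous $b:\G\to\R^2$. The alternating sum of $b$ over the corners of a rectangle $I\times I'$ is $\pm2\big(\nu(I\times I')+\nu(I'\times I)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $g$ does not cross the geodesic of $w$, then $\sigma(\varphi_tw,g)$ does not depend on $t$. If it crosses at time $t_0$, then
\[
\pm\sigma(\varphi_tw,g)\sd(g,\xi^\pm(w))=\int\psi(r)\operatorname{sign}(r+t-t_0)\,dr .
\]
The derivative of this in $t$ is $2\psi(t_0-t)=2\psi(t(\varphi_tw,g))$. This proves (1).

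For (2), substitute $\gamma g$ for $g$ in the integral that defines $u^\pm(\gamma w)$, and use (a).

For (3), let $\xi$ be the common endpoint. The difference $\sigma(w,g)-\sigma(w',g)$ vanishes for $g$ outside a fixed compact set $K$. Apply Lemma \ref{lem.reg} to $\sigma$ and to the coordinates of the measure $\sd(\cdot,\xi)\,\nu|_K$.

For (4), write $\xi=\xi^-(w)$ and $\eta=\xi^+(w)$. If these points are on the same side of $g$, then $\sigma(w,g)=\sd(g,\xi)$. If they are on opposite sides, then $g$ does not contribute to $u^+-u^-$. Therefore
\[
u^+(w)-u^-(w)=\frac12\int\Big(1+\sd(g,\xi)\sd(g,\eta)-s(g)\big(\sd(g,\xi)+\sd(g,\eta)\big)\Big)d\nu(g).
\]
Let $I$ have endpoints $\xi,\xi'$, and let $I'$ have endpoints $\eta,\eta'$. The alternating sum equals
\[
\frac12\int\big(\sd(g,\xi)-\sd(g,\xi')\big)\big(\sd(g,\eta)-\sd(g,\eta')\big)\,d\nu(g).
\]
Up to a null set, this integrand vanishes unless $g$ has one endpoint in $I$ and the other in $I'$. On those geodesics it is a constant, equal to $\pm4$.
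\end{proof}

The function $c(\gamma,\cdot)$ is the devil's staircase mentioned in the Introduction.

\begin{lemma}\label{lem.stair}
For each $\gamma\in\Gamma$ there is $C$ such that $\Leb\{\eta:q^kc(\gamma,\eta)\notin\Z^2\}\le C2^{-k}$ for all $k$.
\end{lemma}

\begin{proof}
The function $\chi(g)=\frac12(s(g)-s(\gamma g))$ on $\supp\nu$ is integer valued, locally constant and compactly supported. Apply (d) to a compact neighborhood $K$ of its support in $\G$.

The set $Z$ has empty interior. So we can cut $\Sc$ at finitely many points outside $Z$, so finely that the following holds. Every product of two of the resulting arcs that meets $\supp\chi$ lies in $K$, and $\chi$ is constant on its intersection with $\supp\nu$. For large $k$ the cut points are outside $Z_k$.

Let $\eta\notin Z_k$, and add $\eta$ to the cut points. Now $\sd(\cdot,\eta)$ is constant in the interior of each of these rectangles. Their boundaries are null by (c). So $c(\gamma,\eta)$ is an integer combination of their masses, and (d) gives $q^kc(\gamma,\eta)\in\Z^2$.
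\end{proof}

\subsection{The measurable model}

\begin{proposition}\label{prop.model}
The map $f$ is measurably isomorphic to a skew product that satisfies H1--H3.
\end{proposition}

\begin{proof}
Let $X\subset T^1\Hy$ be the set of vectors based in a bounded Borel fundamental domain of $\Gamma$. We identify it with $(T^1\Sigma,\mu)$. For $w\in X$ let $\gamma_w\in\Gamma$ be the element with $Tw:=\gamma_w\varphi_1w\in X$. It takes finitely many values.

Use the fiber coordinate $z=y-u^+(w)$. This change of coordinates preserves the volume. By Lemma \ref{lem.u}(1), the flow \eqref{eq.flow} leaves $z$ constant. By Lemma \ref{lem.u}(2), the map $f$ becomes
\[
(w,z)\mapsto(Tw,\,A^{j(w)}z+v(w)),\qquad j(w)=h(\gamma_w),\quad v(w)=-A^{j(w)}c(\gamma_w,\xi^+(w)).
\]

We have $j_n(w)+S_n(w)=\Theta(p(T^nw))-\Theta(p(w))$, which is bounded. So H1 and H2 follow from Section \ref{subsec.surface}. The distribution of $\xi^+(w)$, for $w\in X$, has a bounded density on $\Sc$. So H3 follows from Lemma \ref{lem.stair}.
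\end{proof}

\section{Proof of Theorem A}\label{sec.A}

\begin{proof}[Proof of Theorem A]
We check the four assertions for the map $f$ defined by \eqref{eq.flow}.

\smallskip\noindent\emph{Partial hyperbolicity.}
Give a vertical vector $\dot y$ over $w$ the norm $|A^{-\Theta(p(w))}\dot y|$. This norm is $\Gamma$-invariant. By \eqref{eq.small}, $Df^{\pm1}$ multiplies it by at most $e^\varepsilon$. Let $E^c$ be the sum of the vertical bundle and the direction of the flow. We declare the generator of the flow to be a unit vector orthogonal to the vertical bundle.

The quotient $TM/E^c$ is the sum of the stable and unstable lines of $\varphi_1$, on which lengths are multiplied by $e^{-1}$ and $e$. On continuous lifts of the unstable line to $TM$, the graph transform is a contraction with ratio at most $e^{\varepsilon-1}$. Its fixed point is an invariant line $E^u$. Using $f^{-1}$ we get $E^s$. We give these two lines the norms of their projections and make the three bundles orthogonal. This proves (1).

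Next we find curves in the strong leaves. Let $n^+_r$ and $n^-_r$ be the stable and unstable horocycle flows, so that $n^\pm_r$ preserves $\xi^\pm$. Put
\[
H^\pm_r(w,y)=\big(n^\pm_rw,\ y+u^\pm(n^\pm_rw)-u^\pm(w)\big).
\]
By Lemma \ref{lem.u}(2) these flows commute with $\Gamma$, so they define volume preserving flows on $M$. By Lemma \ref{lem.u}(3), $d(H^\pm_rx,x)\le C|r|$ for $x\in M$. By Lemma \ref{lem.u}(1), $f_{\pm t}H^\pm_r=H^\pm_{re^{-t}}f_{\pm t}$. Hence
\begin{equation}\label{eq.contract}
d(f^{\pm n}H^\pm_rx,\,f^{\pm n}x)\le C|r|e^{-n}\qquad(n\ge0).
\end{equation}
Since $\varepsilon<\frac12$, the leaf $W^s(x)$ consists of the points whose forward orbit approaches that of $x$ at rate $O(e^{-n/2})$, and similarly for $W^u(x)$ \cite{HPS}. So the orbits of $H^+$ lie in leaves of $W^s$, and those of $H^-$ lie in leaves of $W^u$.

\smallskip\noindent\emph{Accessibility.}
We show that $H^+$ and $H^-$ generate a transitive group on the cover $T^1\Hy\times\R^2$. In the disc model put
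\[
t=\log\frac{1-|p(w)|^2}{|p(w)-\xi^+(w)|^2},\qquad z=y-u^+(w),\qquad\mathbf v=(t,z)\in\R^3 .
\]
Then $(\xi^-,\xi^+,\mathbf v)$ identifies the cover with $\G\times\R^3$. The orbits of $H^+$ are the sets where $\xi^+$ and $\mathbf v$ are constant. The orbits of $H^-$ are the sets where $\xi^-$ and $\mathbf v+\mathbf b(\xi^-,\xi^+)$ are constant, with
\[
\mathbf b(\xi,\eta)=\big(2\log|\xi-\eta|,\ b(\xi,\eta)\big).
\]
So every path in $\G$ made of horizontal and vertical segments lifts to a path along these orbits. Lifting commutes with translations of $\mathbf v$. Going around a rectangle translates $\mathbf v$ by the alternating sum of $\mathbf b$ over its corners, up to sign.

Let $V\subset\R^3$ be the group generated by these alternating sums. Any two points of $\G$ are joined by a path of the above kind. Hence every orbit of the group generated by $H^\pm$ projects onto $\G$ and is invariant under $V$. It remains to show that $V=\R^3$.

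Rectangles can be shrunk continuously to a point, so $V$ is arcwise connected. An arcwise connected subgroup of $\R^3$ is a linear subspace \cite{Yam}. The first coordinate of an alternating sum is twice the logarithm of a cross ratio, which is $\Gamma$-invariant. The other two are given by Lemma \ref{lem.u}(4). By (a) and the surjectivity of $h$, the space $V$ is therefore invariant under $\operatorname{diag}(1,A)$.

This matrix has the distinct eigenvalues $1,\lambda,\lambda^{-1}$, so $V$ is a sum of eigenlines. Consider the rectangle $J_-\times J_+$. Its cross ratio is not $1$, and by (b) the other two eigencoordinates of its alternating sum are also nonzero. Hence $V=\R^3$, which proves (2).

\smallskip\noindent\emph{The Kolmogorov property.}
Choose finite partitions $\mathcal P_1\le\mathcal P_2\le\cdots$ of $M$ with diameters tending to zero, such that the $r$-neighborhood of the boundary of $\mathcal P_k$ has volume at most $C_kr$. Fix $k$ and $r$. By \eqref{eq.contract} and the Borel--Cantelli lemma, for almost every $x$ the forward $\mathcal P_k$-itineraries of $x$ and $H_r^+x$ eventually agree. The same holds for the backward itineraries and $H_r^-$. So every $\phi\in L^2(M)$ which is measurable for the Pinsker $\sigma$-algebra is invariant under both flows $H^\pm$.

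Lift such a $\phi$ to $T^1\Hy\times\T^2$, and let $\hat\phi(w,k)$, $k\in\Z^2$, be its Fourier coefficients in $y$. The flows $H^\pm$ act on the fibers by translations. So $|\hat\phi(\cdot,k)|$ is invariant under both horocycle flows. These generate $\mathrm{PSL}(2,\R)\cong T^1\Hy$, and hence $|\hat\phi(\cdot,k)|$ is almost everywhere equal to a constant $d_k$.

Invariance under $\Gamma$ gives $d_{Ak}=d_k$. Since $\sum d_k^2<\infty$, we get $d_k=0$ for $k\ne0$. Finally $\hat\phi(\cdot,0)$ is itself invariant under both horocycle flows, so it is constant. Thus $\phi$ is constant, which proves (3).

\smallskip\noindent\emph{Failure of the Bernoulli property.}
Assertion (4) follows from Proposition \ref{prop.model} and Theorem \ref{thm.abstract}, with $E$ equal to the whole space.
\end{proof}

\section{Proof of Theorem B}\label{sec.B}

\begin{proof}[Proof of Theorem B]
The map $f$ is a Kolmogorov diffeomorphism, so it is ergodic and has finite positive entropy. By Proposition \ref{prop.model} and Theorem \ref{thm.abstract}, none of its first return maps is Bernoulli. So $f$ is not loosely Bernoulli.

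For an integer $l\ge1$, the measure $\nu/l$ satisfies (a)--(d) of Proposition \ref{prop.current}, with $lq$ in place of $q$. So everything above applies to the drift $\tau/l$. As $l\to\infty$, the corresponding maps converge in $\C^{1+\alpha}$ to the real analytic diffeomorphism of $M$ induced by $(w,y)\mapsto(\varphi_1w,y)$.
\end{proof}

\section{Appendix: The winding of geodesics}

We prove Lemma \ref{lem.winding} with twisted Laplacians, in the manner of \cite{PS}.

\begin{proof}[Proof of Lemma \ref{lem.winding}]
For real $\vartheta$, let $\mathcal H_\vartheta$ be the space of functions $ue^{i\vartheta\Theta}$ on $\Hy$ with $u\in L^2(\Sigma)$. We first show that, for small $|\vartheta|$, the positive Laplacian on $\mathcal H_\vartheta$ has spectrum in $[c_0\vartheta^2,\infty)$, for some $c_0>0$.

Put $D=\|du+i\vartheta u\omega\|$, and let $\bar u$ be the mean of $u$. The Poincar\'e inequality gives $\|u-\bar u\|\le C(D+|\vartheta|\|u\|)$. Since $\omega$ is orthogonal to exact forms, $|\vartheta\int u|\omega|^2|\le CD$. So $|\vartheta\bar u|\le C(D+|\vartheta|\|u-\bar u\|)$. Together these give $|\vartheta|\|u\|\le C(D+\vartheta^2\|u\|)$, and the claim follows.

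Let $\mathsf M_n$ be the operator of averaging over circles of radius $n$. On eigenfunctions with eigenvalue $s(1-s)$, where $\frac12\le\operatorname{Re}s\le1$, it acts as multiplication by the spherical function
\[
\Phi_n(s)=\frac1{\pi}\int_0^{\pi}\big(e^n\cos^2x+e^{-n}\sin^2x\big)^{s-1}dx .
\]
We have $|\Phi_n(s)|\le\Phi_n(\operatorname{Re}s)$. On the real line $\Phi_n$ is convex and symmetric about $\frac12$, so it is nondecreasing on $[\frac12,1]$. Dropping the term $e^{-n}\sin^2x$ gives $\Phi_n(s)\le Ce^{-(1-s)n}$ for $s\in[\frac34,1]$.

For $|\vartheta|\le\vartheta_0$, with $\vartheta_0$ small, all eigenvalues on $\mathcal H_\vartheta$ have $\operatorname{Re}s\le1-c_0\vartheta^2$. Normalizing the area of $\Sigma$, we obtain
\[
\Big|\int e^{i\vartheta S_n}d\mu\Big|=\big|\langle\mathsf M_ne^{i\vartheta\Theta},e^{i\vartheta\Theta}\rangle\big|\le Ce^{-c_0\vartheta^2n}.
\]
Choose a nonnegative integrable function on $\R$ which is at least $1$ on $[-R,R]$ and whose Fourier transform is supported in $[-\vartheta_0,\vartheta_0]$, for instance a rescaled Fej\'er kernel. Fourier inversion gives
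\[
\mu(|S_n|\le R)\le C\int_{-\vartheta_0}^{\vartheta_0}e^{-c_0\vartheta^2n}\,d\vartheta\le Cn^{-1/2}.\qedhere
\]
\end{proof}

\end{document}
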